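```latex
\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\newtheorem*{standing}{Standing Hypothesis}

\newcommand{\R}{\mathbb R}
\newcommand{\bd}{\partial}
\newcommand{\Hd}{\mathcal Hd}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\inter}{int}

\title[Detecting products and buildings]{Detecting products and buildings\\ from closed subsets of a CAT(0) boundary}
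\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a proper, geodesically complete CAT(0) space. Suppose a proper nonempty closed subset of $\bd X$ contains both endpoints of a line whenever it contains one. We prove that $X$ is a product, a higher rank symmetric space, or a Euclidean building. No group action and no bound on dimension is assumed.

The same conclusion follows from any proper nonempty closed set invariant under a group that satisfies the duality condition. For such groups, an invariant set of circumradius less than $\arccos(-\frac1{n+1})$, where $n=\dim\bd X$, forces a product splitting. This constant is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Products, higher rank symmetric spaces and Euclidean buildings all have boundaries that are layered into distinguished closed subsets. One would like to recognize these spaces from a single such subset.

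Ricks \cite{Ri1} did this for products. Let $X$ be a proper CAT(0) space with finite-dimensional Tits boundary, and let $G$ act minimally on $X$ with no fixed point at infinity. He proved that $X$ splits if $\bd X$ has a nonempty invariant subset of circumradius at most $\frac\pi2$. For geometric actions he also obtained a splitting from any proper nonempty closed invariant $\pi$-convex set.

Invariant sets of larger circumradius do occur in irreducible spaces, so a general statement must allow symmetric spaces and buildings. Call $X$ \emph{standard} if it is a nontrivial product, a symmetric space of rank at least $2$, or a Euclidean building of dimension at least $2$. Call $A\subseteq\bd X$ \emph{involutive} if every geodesic line with one endpoint in $A$ has both endpoints in $A$.

Eberlein \cite{Eb} showed that a Hadamard manifold with a proper nonempty closed involutive set is standard. Lytchak \cite{Ly} proved an analogue for finite-dimensional, geodesically complete CAT(1) spaces, but Tits boundaries need not have either property. Bennett, Mooney and Spatzier \cite{BMS} treated involutive sets that are also $\pi$-convex. Under a geometric action, Ricks \cite{Ri2} and Stadler \cite{St3} studied arbitrary closed invariant sets in one-dimensional Tits boundaries. In higher dimensions, again under a geometric action, Stadler obtained rigidity from closed involutive sets, first in the presence of a periodic Morse flat \cite{St2} and then without one \cite{St4}. This leaves two questions.
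\begin{enumerate}
\item Does an involutive set detect standard spaces when no group acts at all?
\item How far above $\frac\pi2$ can the circumradius of an invariant set be and still force a product splitting?
\end{enumerate}
We answer the first question for all proper, geodesically complete spaces.

\begin{maintheorem}\label{A}
A proper, geodesically complete \textnormal{CAT(0)} space $X$ is standard if and only if $\bd X$ contains a proper nonempty closed involutive subset.
\end{maintheorem}

Let $G\le\Isom(X)$. Points $p,q\in\bd X$ are \emph{dual} if $g_ix\to p$ and $g_i^{-1}x\to q$ for some $g_i\in G$ and $x\in X$. The \emph{duality condition} of Chen and Eberlein \cite{CE} asks that the endpoints of every line be dual. A \emph{minimal set} is a minimal nonempty closed $G$-invariant subset of $\bd X$. In the next result, $G$ need not be discrete or cocompact.

\begin{maintheorem}\label{B}
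Let $X$ be a proper, geodesically complete \textnormal{CAT(0)} space with $|\bd X|\ge3$, and let $G\le\Isom(X)$ have limit set $\bd X$. Assume that some line has each endpoint in a minimal set. (Both assumptions on $G$ follow from the duality condition.) If $\bd X$ contains a proper nonempty closed $G$-invariant subset, then $X$ is standard.
\end{maintheorem}

This answers the second question under the duality condition.

\begin{maincorollary}\label{C}
Let $X$ be a proper, geodesically complete \textnormal{CAT(0)} space with $|\bd X|\ge3$. Let $A\subseteq\bd X$ be nonempty and closed, and either involutive or invariant under a group satisfying the duality condition. Then $X$ splits as a nontrivial product in each of the following cases.
\begin{enumerate}
\item $A$ has circumradius at most $\frac\pi2$.
\item The Tits boundary has finite dimension $n$, and $A$ has circumradius less than $\arccos(-\frac1{n+1})$.
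\end{enumerate}
For every $n\ge1$ the constant in \textnormal{(2)} is optimal, even for geometric actions.
\end{maincorollary}

Thus, for geodesically complete spaces and groups with the duality condition, the theorem of \cite{Ri1} holds with no hypothesis on dimension and with the sharp constant in place of $\frac\pi2$. We do not prove Theorem~\ref{B} for all geometric actions, since the duality condition is not known for them. Section~\ref{conclusion} describes the case that remains.

The proof of Theorem~\ref{A} starts from the equidistant decomposition of $\bd X$ into minimal closed involutive sets. This idea is due to Lytchak \cite{Ly}, and Stadler \cite{St2} adapted it to ideal boundaries. We then cover $\bd X$ by congruent convex chambers, modeled on the very spherical sets of Balser and Lytchak \cite{BL}. A Baire category argument in one space of directions (Lemma~\ref{mirror}) replaces the use of group dynamics. A first variation argument (Lemma~\ref{derivative}) then shows that the chambers are polytopes, and that a continuous family of chambers around a facet forces a splitting.

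\section{Types in $\bd X$}

\begin{convention}
Throughout, $X$ is a proper, geodesically complete CAT(0) space with more than one point. Topological terms for $\bd X$ refer to the cone topology unless stated otherwise. Distances refer to the angle metric $d$, and $\ip\xi\eta=\cos d(\xi,\eta)$. Points at distance $\pi$ are \emph{antipodal}, and the endpoints of a line are \emph{opposite}. We put $\Hd(\xi,A)=\sup_{a\in A}d(\xi,a)$, so the circumradius of $A$ is $\inf_\xi\Hd(\xi,A)$.
\end{convention}

Let $\Sigma_x$ be the space of directions at $x$, and let $\log_x\colon\bd X\to\Sigma_x$ be the natural map. We use three standard facts.
\begin{enumerate}
\item[(F1)] For fixed $x$, the angle $\angle_x$ is continuous on $\bd X\times\bd X$ and is at most $d$. As $x$ runs along a ray to $\xi$, the angle $\angle_x(\xi,\eta)$ increases to $d(\xi,\eta)$. If $\angle_x(\xi,\eta)=d(\xi,\eta)$, distances between the rays from $x$ to $\xi$ and $\eta$ obey the Euclidean law of cosines \cite[II.9]{BH}.
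\item[(F2)] Each $\Sigma_x$ is a compact, geodesically complete CAT(1) space, and $\log_x$ is onto. For some $x_0\in X$, the space $\Sigma_{x_0}$ is a Euclidean unit sphere \cite{LN}. In particular, for $v,w\in\Sigma_x$ there is an antipode $v'$ of $v$ with $\angle(v,w)+\angle(w,v')=\pi$.
\item[(F3)] In a CAT(1) space, the homogeneous extension of $\cos d(\cdot,y)$ to the Euclidean cone is concave. Indeed, it is minus a Busemann function on a CAT(0) space.
\end{enumerate}

\begin{lemma}\label{distance}
Let $A\subseteq\bd X$ be nonempty, closed and involutive. For all $\xi\in\bd X$ and $x\in X$,
\[
d(\xi,A)=\min_{a\in A}\angle_x(\xi,a)=\pi-\max_{a\in A}\angle_x(\xi,a)=\pi-\Hd(\xi,A),
\]
and $\xi$ has a nearest point in $A$. The function $d(\cdot,A)$ is continuous and takes equal values at antipodal points.
\end{lemma}

\begin{proof}
The set $A_x=\log_xA$ contains all antipodes of its points. By (F2), the set of angles from any $v\in\Sigma_x$ to points of $A_x$ is therefore symmetric about $\frac\pi2$. This gives the middle equality. With the triangle inequality, it also shows that antipodal directions have the same distance to $A_x$.

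Let $\ell$ be a line from $\xi'$ to $\xi$ through $x$. By (F1), $\min_a\angle_{\ell(t)}(\xi,a)$ is nondecreasing in $t$ and $\min_a\angle_{\ell(t)}(\xi',a)$ is nonincreasing. They are equal, so both are a constant $g$. Letting $t\to\infty$ in the middle equality gives $\Hd(\xi,A)=\pi-g$. The compact sets $\{a\in A:\angle_{\ell(t)}(\xi,a)\le g\}$ are nonempty and nested, so some $a\in A$ has $d(\xi,a)\le g$. Hence $d(\xi,A)=g$.

Continuity now follows from (F1). If $d(\xi,\eta)=\pi$, then $d(\eta,A)\ge\pi-\Hd(\xi,A)=d(\xi,A)$, and the reverse inequality holds by symmetry.
\end{proof}

\begin{definition}
Points $\xi,\eta\in\bd X$ have the same \emph{type} if $d(\xi,A)=d(\eta,A)$ for every nonempty closed involutive set $A$. Write $\theta(\xi)$ for the set of points having the type of $\xi$, and put $\delta(\xi,\eta)=d(\xi,\theta(\eta))$. Call $\xi,\eta$ \emph{near} if $d(\xi,\eta)=\delta(\xi,\eta)$.
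\end{definition}

By Lemma~\ref{distance}, each type is closed and contains all antipodes of its points. A closed involutive set contains every type that it meets. The number $\delta(\xi,\eta)$ is the distance between the two types, and is at most $\frac\pi2$. Finally, the type of $\xi$ is determined by $\log_x\xi$ for any one $x$.

\section{Rigid Cells}

A \emph{cell} is a closed subset $C$ of the unit sphere $S(V)$ of a finite-dimensional Euclidean space $V$ such that $\cone C$ is convex with nonempty interior. A function on $C$ is \emph{linear} if it is the restriction of a linear function on $V$. We regard geodesic segments in $\bd X$ as maps of one-dimensional cells.

\begin{definition}
A map $c\colon C\to\bd X$ is \emph{rigid} if, for all $x\in X$ and $w\in\Sigma_x$, the map $\log_x\circ\, c$ is an isometric embedding and $u\mapsto\cos\angle(\log_xc(u),w)$ is linear.

A \emph{flat for $c$} is an isometric embedding $F\colon V\to X$ whose boundary map $F_\infty\colon S(V)\to\bd X$ extends $c$. The map $u\mapsto F_\infty(-u)$ on $C$ is then an \emph{opposite} of $c$. We call $c$ \emph{tame} if it belongs to a family of rigid maps that is closed under taking opposites.
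\end{definition}

By (F1), a rigid map is an isometric embedding, and $\ip{c(\cdot)}y$ is linear for every $y\in\bd X$. We write $\bd F$ for the image of $F_\infty$.

\begin{lemma}\label{flats}
Let $c$ be rigid and $u\in C$. Every line $\ell$ with $\ell(\infty)=c(u)$ lies in a flat for $c$. If $u\in\inter C$, the image of this flat is unique.
\end{lemma}

\begin{proof}
By (F1), the rays from any point to $c(C)$ form an isometric copy of $\cone C$. These cones, based at $\ell(-t)$, increase with $t$. If $u\in\inter C$, their union is a flat, and it is the only possible one. In particular there is a flat for $c$ through every point. For general $u$, take such a flat through $\ell(-t)$. It contains $\ell([-t,\infty))$ and the cone based at $\ell(0)$. Pass to a sublimit as $t\to\infty$.
\end{proof}

\begin{lemma}\label{criterion}
Let $0<d(\xi,\eta)<\pi$. Suppose that for every $x$ and every antipode $v'$ of $\log_x\xi$ we have $\angle_x(\xi,\eta)=d(\xi,\eta)$ and $\angle(\log_x\eta,v')=\pi-d(\xi,\eta)$. Then the segment $[\xi,\eta]$ is rigid.
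\end{lemma}

\begin{proof}
The $1$-Lipschitz map $\log_x$ is isometric on $[\xi,\eta]$. Given $w\in\Sigma_x$, choose $v'$ by (F2) for $v=\log_x\xi$. The image of the segment extends to a geodesic from $v$ to $v'$, whose cone is a half-plane. On this half-plane $\cos\angle(\cdot,w)$ is concave and homogeneous, and its values at $v$ and $v'$ sum to zero. Such a function is linear.
\end{proof}

\begin{lemma}\label{tame}
Segments between near points are tame. Restrictions of tame maps to smaller cells, of any dimension, are tame. Pointwise limits of tame maps $C\to\bd X$ are tame.
\end{lemma}

\begin{proof}
Let $\xi,\eta$ be near. Lemma~\ref{distance} for $A=\theta(\eta)$ gives $\angle_x(\xi,\eta)\ge\delta(\xi,\eta)$ and $\angle(\log_x\eta,v')\le\pi-\delta(\xi,\eta)$, so Lemma~\ref{criterion} applies. An opposite segment has the same length and the same types at its endpoints, so its endpoints are near as well.

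Let $F_1$ be a flat for a restriction $c|_{C_1}$. Take a line in $F_1$ pointing to a relative interior point of $c(C_1)$. By Lemma~\ref{flats}, a flat for $c$ contains this line, and hence contains $F_1$. So opposites of $c|_{C_1}$ are restrictions of opposites of $c$.

Let $c$ be a pointwise limit of tame maps $c_i$. It is rigid by (F1). Let $F$ be a flat for $c$ and $u\in\inter C$. Choose flats $F_{i,t}$ for $c_i$ with $F_{i,t}(-tu)=F(-tu)$. As $i\to\infty$ they converge to $F$ on $-tu+\cone C$, and these sets exhaust $V$. So every opposite of $c$ is again a limit of tame maps.
\end{proof}

The next lemma is a variant of \cite[Lemma 3.2]{BL}.

\begin{lemma}\label{hull}
Let $c\colon C\to\bd X$ be tame, let $u\in\inter C$, and let $[c(u),\eta]$ be a tame segment. Suppose $c(C)\cup\{\eta\}$ contains no antipodal pair. Then its convex hull is the image of a tame map.
\end{lemma}

\begin{proof}
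For each $x$, the linear function $\cos\angle_x(c(\cdot),\eta)-\ip{c(\cdot)}\eta$ is nonnegative and vanishes at $u$, so it is zero. Choose a unit vector $e\in V\oplus\R$ with $\ip{u'}e=\ip{c(u')}\eta$ for all $u'\in C$. Let $C'$ be the cell spanned by $C$ and $e$. Define $c'$ on $C'$ by sending each arc $[e,u']$ to the geodesic $[\eta,c(u')]$.

Every triangle $\eta\,c(u')\,c(u'')$ gives equality in the CAT(1) comparison, and so spans a spherical triangle \cite[II.2]{BH}. The same holds for its image in $\Sigma_x$. Hence $c'$ is well defined, and $c'$ and $\log_x\circ\,c'$ are isometric embeddings.

For $w\in\Sigma_x$, the function $\cos\angle(\log_xc'(\cdot),w)$ is concave on $\cone C'$, and linear on $C$ and on $[u,e]$. Let $\mu$ be the linear function that agrees with it on those two sets. It is at least $\mu$ everywhere, with equality at interior points of $C'$. So it equals $\mu$, and $c'$ is rigid. Every opposite of $c'$ arises by the same construction from opposites of $c$ and of the segment, so $c'$ is tame.
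\end{proof}

\begin{lemma}\label{splitting}
Let $A$ be nonempty, closed and involutive. If $d(p,A)=\frac\pi2$ for some $p\in\bd X$, then $X$ splits as a nontrivial product.
\end{lemma}

\begin{proof}
Put $B=\{d(\cdot,A)=\frac\pi2\}$ and $A'=\{d(\cdot,B)=\frac\pi2\}\supseteq A$. By Lemma~\ref{distance}, these sets are closed and involutive, and all $b\in B$ and $a\in A'$ are near, at distance $\frac\pi2$. Also $B=\{\Hd(\cdot,A)\le\frac\pi2\}$, so $B$ is $\pi$-convex.

Let $\xi\notin B$, and let $b$ be a nearest point of $B$. The segment $[b,\xi]$ is tame, so it extends in the boundary of a flat to a segment $[b,a]$ of length $\frac\pi2$. For $y\in B$, convexity of $B$ shows that $\ip\cdot y$ has nonpositive derivative at $b$ along this segment. By (F3), $\ip ay\le0$. Hence $a\in A'$.

So $\bd X$ is the union of the rigid segments $[b,a]$ with $b\in B$ and $a\in A'$. Linearity in each variable gives
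\[
\ip{b\cos t+a\sin t}{b'\cos t'+a'\sin t'}=\ip b{b'}\cos t\cos t'+\ip a{a'}\sin t\sin t'.
\]
Thus $\bd X$ is the spherical join $B*A'$, and $X$ splits by \cite[II.9.24]{BH}.
\end{proof}

\section{Chambers}

\begin{standing}
Until the end of Section~\ref{facets}, $\bd X$ contains a proper nonempty closed involutive set, and $X$ is not a nontrivial product.
\end{standing}

There are at least two types, so there is a tame segment of positive length. The domain of a rigid map contains no antipodal pair. Otherwise $X$ would be a union of parallel lines, so it would split or be equal to $\R$. Domains of rigid maps embed in $\Sigma_{x_0}$, so their dimensions are bounded.

Let $k\ge1$ be the largest dimension of the domain of a tame map. Among $k$-dimensional domains there is one of largest volume. Indeed, take a Hausdorff limit of a maximizing sequence and apply Lemma~\ref{tame} to the cells in its interior. Fix such a domain $C\subset S(V)$. A \emph{chamber} is the image of a tame map $C\to\bd X$. Interiors and boundaries of chambers are understood as in $C$.

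\begin{lemma}\label{maximal}
\begin{enumerate}
\item A tame segment that starts at an interior point of a chamber lies in that chamber.
\item Let $P$ be a compact convex subset of a chamber. Any chamber that contains a relative interior point of $P$ contains $P$.
\end{enumerate}
In particular, an interior point of a chamber lies in no other chamber.
\end{lemma}

\begin{proof}
If (1) fails, stop the segment just after it leaves the chamber. Lemma~\ref{hull} then gives a tame map with larger dimension or larger volume.

For (2), let $p$ be the given point, and let $q$ be an interior point of the second chamber close to $p$. The hull of $P$ and $q$ is tame by Lemma~\ref{hull}. Apply (1) to the segments from $q$ to $P$.
\end{proof}

\begin{lemma}\label{profile}
Let $c\colon C\to\bd X$ be tame, and let $F$ be a flat for $c$. Let $w$ be a great arc in $S(V)$, and let $\gamma$ be a geodesic of length at most $\pi$ that agrees with $F_\infty\circ w$ on a nondegenerate initial interval. Then $\gamma(t)$ and $F_\infty(w(t))$ have the same type for all $t$. They are equal if $w([0,t])\subseteq C$.
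\end{lemma}

\begin{proof}
Prolong $\gamma|_{[0,t]}$ backward in $\bd F$ to length $\pi$. This is a local geodesic, so $\gamma(t)$ is antipodal to $F_\infty(-w(t))$. That proves the first claim. For the second, $\ip{c(w(s))}{\gamma(t)}$ is linear in $w(s)$ and equals $\cos(t-s)$ for small $s$. So it equals $1$ at $s=t$.
\end{proof}

It follows that $\theta\circ F_\infty$ depends only on $c$. Fix a tame map $c_0$, and let $\tau$ be this function on $S(V)$ for $c_0$. Let $\cC$ be the set of tame maps $C\to\bd X$ that have the same function $\tau$. It is closed under opposites. It is also compact under pointwise convergence, as one sees by taking limits of flats through a fixed point.

\begin{lemma}\label{cover}
\begin{enumerate}
\item For $y\in\bd X$ and $u\in C$, there are $c\in\cC$ and $z\in C$ with $c(z)=y$ and $d(z,u)=\delta(y,c_0(u))$.
\item Every chamber is the image of some $c\in\cC$. If $\tau(u)=\tau(u')$ with $u,u'\in C$, then $u'\in\Isom(C)u$.
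\item The formula $r(c(u))=d(u,\bd C)$, for $c\in\cC$, defines a function on $\bd X$ that depends only on type. The set $\cN=r^{-1}(0)$ is closed and involutive, and $r=d(\cdot,\cN)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{flats}, the closed set $\{c(u):c\in\cC\}$ is involutive, so it is the whole type $\tau(u)$. Suppose $u\in\inter C$, and let $c(u)$ be a nearest point of this type to $y$. The segment $[c(u),y]$ is tame, so $y\in c(C)$. This proves (1) for interior $u$, and compactness of $\cC$ gives the rest.

The first claim in (2) follows from (1) and Lemma~\ref{maximal}. For the second, let $u_j\to u'$ be interior points. By (1), $c_0(u_j)=c_j(z_j)$ with $c_j\in\cC$ and $d(z_j,u)\le d(u_j,u')$. As $c_j$ and $c_0$ have the same image, $z_j\in\Isom(C)u_j$. Let $j\to\infty$.

In (3), $r$ is well defined by Lemma~\ref{maximal}, and it depends only on type by (1). The set $\cN$ is closed because $\cC$ is compact. If $r(y)>0$, a nearest point of $\cN$ to $y$ is near $y$, so it lies on the boundary of the chamber of $y$.
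\end{proof}

The next lemma says that chambers have no canonical prolongation.

\begin{lemma}\label{prolong}
Let $w\in S(V)\setminus C$. There is no nonempty family of tame maps $C\to\bd X$, closed under opposites, such that for each member $c$ the point $F_\infty(w)$ is the same for all flats $F$ for $c$.
\end{lemma}

\begin{proof}
Suppose there is such a family. Choose $q\in\inter C$ with $q\ne-w$, and consider the segments $[c(q),F_\infty(w)]$. Every line to $c(q)$ lies in a flat for $c$, so these segments are rigid by Lemma~\ref{criterion}.

A flat for such a segment contains a line to an interior point of the segment that lies in $c(\inter C)$. By Lemma~\ref{flats} it is therefore contained in a flat for $c$. So an opposite segment is of the same kind, for an opposite of $c$. The segments are thus tame, which contradicts Lemma~\ref{maximal}(1).
\end{proof}

\section{Reflecting Chambers}

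Call $b\in\bd C$ \emph{accessible} if it is a nearest boundary point to some $q\in\inter C$. Accessible points are dense in $\bd C$. At an accessible point, $\bd C$ lies between a supporting hypersphere and an inscribed ball, so there is a unique inward unit normal $\nu$. Put $b^\pm(s)=b\cos s\pm\nu\sin s$. Let $s_b$ be the largest $s\le\pi$ with $b^+([0,s])\subseteq C$.

\begin{lemma}[Reflection Lemma]\label{mirror}
If $b$ is accessible, then $\tau(b^-(s))=\tau(b^+(s))$ for $0\le s\le s_b$. For every $c\in\cC$ and every flat $F$ for $c$, the arc $F_\infty(b^-([0,s_b]))$ lies in a chamber.
\end{lemma}

\begin{proof}
We work in the Euclidean space whose unit sphere is $\Sigma_{x_0}$, and write a hat for images under $\log_{x_0}$. For $c\in\cC$, the map $\hat c$ extends to a linear isometric embedding of $V$. By Lemma~\ref{distance}, distances to types and to $\cN$ can be computed in this sphere. Let $L=\tau(b)$, and let $b$ be nearest to $q=b^+(s_0)$. Since $\hat c(q)$ has distance $s_0$ from $\hat\cN$, there is a constant $K$ such that
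\begin{equation}\label{ball}
\ip y{\hat c(\nu)}\le K|y-\hat c(b)|^2\qquad\text{for all } c\in\cC,\ y\in\hat\cN.
\end{equation}

The compact set $\{(\hat c(b),\hat c(\nu)):c\in\cC\}$ projects onto $\hat L$. Its fibers depend upper semicontinuously on the point of $\hat L$. By the Baire category theorem, they depend continuously at some $v\in\hat L$ \cite{Fo}. Fix $c\in\cC$ with $\hat c(b)=v$, and put $e=\hat c(\nu)$. We claim that
\begin{equation}\label{tangent}
\ip ye=o(|y-v|)\qquad\text{as } y\to v \text{ in } \hat\cN.
\end{equation}

The upper bound is \eqref{ball}. For the lower bound, first let $y\in\hat L$. By the choice of $v$, we can write $y=\hat c_y(b)$ with $\hat c_y(\nu)\to e$. Then \eqref{ball} for $c_y$ gives $\ip{y-v}{\hat c_y(\nu)}\ge-K|y-v|^2$, which proves \eqref{tangent} on $\hat L$.

Now let $y\in\hat\cN$ and $t=|y-v|$. By Lemma~\ref{cover}, $y=\hat c_1(b_1)$ with $c_1\in\cC$, $b_1\in\bd C$ and $|b_1-b|\le t$. Since $b$ is accessible, there is $b_2\in\bd C$ with $b_1+b_2=2b+O(t^2)$. Hence
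\[
\ip ye=2\ip{\hat c_1(b)}e-\ip{\hat c_1(b_2)}e+O(t^2)\ge-o(t),
\]
by the case of $\hat L$ and by \eqref{ball}. This proves \eqref{tangent}.

Put $\zeta_t=v\cos t-e\sin t$. For $y\in\hat\cN$ within $2t$ of $v$, \eqref{tangent} gives
\begin{equation}\label{zeta}
\ip{\zeta_t}y=\bigl(1-\tfrac12|y-v|^2\bigr)\cos t+o(t^2).
\end{equation}
So $\zeta_t$ has distance $t-o(t)$ from $\hat\cN$. By Lemma~\ref{cover}, $\zeta_t=\hat c_t(z_t)$ with $c_t\in\cC$, $d(z_t,b)\le t$ and $d(z_t,\bd C)=t-o(t)$. This forces $z_t=b+t\nu+o(t)$. The point $\hat c_t(b)\in\hat\cN$ is within $t$ of $\zeta_t$, so \eqref{zeta} gives $\hat c_t(b)=v+o(t)$. Therefore $\hat c_t(\nu)\to-e$.

A sublimit $c'\in\cC$ of the $c_t$ has $\hat c'(b)=v$ and $\hat c'(\nu)=-e$. If $F$ is a flat for $c$ through $x_0$, then $F_\infty(b^-(s))$ and $c'(b^+(s))$ have the same direction at $x_0$. So they have the same type, which is the first claim.

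Now let $F$ be a flat for any member of $\cC$. By the first claim, $r(F_\infty(b^-(s)))$ is positive for $0<s<s_b$ and equals $s_0$ at $s=s_0$. So $F_\infty(b)$ and $F_\infty(b^-(s_0))$ are near, and the segment between them lies in a chamber by Lemma~\ref{maximal}. By Lemma~\ref{profile}, the arc stays in this chamber as long as $r>0$.
\end{proof}

\begin{lemma}\label{derivative}
Let $\Lambda\subseteq\bd X$ be an isometric copy of a cell, let $b$ be an interior point of $\Lambda$, and let $y\in\bd X$. Let $g$ be the directional derivative at $b$ of the concave function $\ip\cdot y$ on $\cone\Lambda$. Then $g$ is concave and homogeneous, and $g(w+\lambda b)=g(w)+\lambda\ip by$ for $\lambda\in\R$. Moreover, $g$ is linear on every convex subset of $\Lambda$ that lies in a chamber and contains no antipode of $b$.
\end{lemma}

\begin{proof}
Only the last claim needs proof. If $d(b,y)$ is $0$ or $\pi$, then $g=\pm\ip b\cdot$. Otherwise let $y_s$ be the geodesic from $b$ to $y$. For $w\in\Lambda$ with $d(b,w)<\pi$, the first variation formula, applied twice, gives
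\begin{align*}
g(w)-\ip by\ip bw&=\sin d(b,y)\,\sin d(b,w)\cos\angle_b(y,w)\\
&=\sin d(b,y)\,\lim_{s\to0}\frac{\ip{y_s}w-\ip bw}s .
\end{align*}
On a chamber, the right side is a limit of linear functions of $w$.
\end{proof}

\begin{proposition}\label{tiling}
The cell $C$ is a polytope, and $\Isom(C)$ is finite. If $F$ is a flat for a chamber, then $\bd F$ is a union of finitely many chambers. Each facet of one of them is a facet of exactly one other.
\end{proposition}

\begin{proof}
Let $b$ be accessible, with normal $\nu$. We claim that $\bd C$ agrees with $\nu^\perp$ near $b$. If not, there are accessible points $b_1\to b$ with $\ip{b_1}\nu>0$. Their normals tend to $\nu$, and the lengths $s_{b_1}$ are bounded below. So for some $b_1$, a short initial piece of the arc $b_1^-$ starts in $\{\ip\cdot\nu>0\}$ and reaches $\{\ip\cdot\nu<0\}$.

Let $F$ be a flat for $c\in\cC$, let $y\in\bd X$, and apply Lemma~\ref{derivative} to $\Lambda=\bd F$ at $b$. The function $g$ is linear on $C$. Hence it equals a linear function $\mu$ on the half-space $\{\ip\cdot\nu\ge0\}$, which is the closure of $\cone C+\R b$. By concavity, $g\le\mu$ everywhere. By Lemma~\ref{mirror}, $g$ is linear on our piece of $b_1^-$, so $g=\mu$ along it. The convex cone $\{g=\mu\}$ thus contains a half-space and a point outside it, and so it is all of $V$.

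The function $\ip{F_\infty(\cdot)}y$ is therefore differentiable at $b$. It is linear on each of the arcs $b^\pm([0,s])$ for small $s$, so it is linear on their union. Take $y=F'_\infty(b^-(s))$ for another flat $F'$ for $c$. Comparing values along $b^+$ gives $\ip{F_\infty(b^-(s))}y=1$, so $F_\infty(b^-(s))=y$. This contradicts Lemma~\ref{prolong} and proves the claim.

So $b$ lies in the relative interior of a face of codimension one. Let $P$ be the image of this face under $c$. By Lemma~\ref{maximal}(2), the chamber given by Lemma~\ref{mirror} contains $P$. It therefore shares an open subset with $\bd F$, and so lies in $\bd F$ by Lemma~\ref{profile}. Different faces give different chambers. Chambers have equal volume and disjoint interiors, so $\bd F$ contains only finitely many. Thus finitely many faces cover a dense subset of $\bd C$, and $C$ is a polytope. It contains no antipodal pair, so $\Isom(C)$ is finite.

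The construction applies to every facet of every chamber in $\bd F$. By Lemma~\ref{maximal}(2), the facet is a full facet of the new chamber. So the union of these chambers is a closed set whose frontier has codimension at least two, and it must be all of $\bd F$.
\end{proof}

\begin{corollary}\label{crossing}
In Lemma~\ref{profile}, $\gamma$ stays in a single chamber on each interval where $r\circ F_\infty\circ w>0$.
\end{corollary}

\begin{proof}
Let $t$ lie in such an interval. A nearest point to $F_\infty(w(t))$ of any given type lies in its chamber. By Lemma~\ref{cover}(2) and finiteness of $\Isom(C)$, the points $F_\infty(w(t))$ and $F_\infty(w(t'))$ are therefore near when $t'$ is close to $t$. The points $\gamma(t)$ and $\gamma(t')$ have the same types and the same distance, so they are near too. Apply Lemma~\ref{maximal}(1).
\end{proof}

\section{Facets and the Proof of Theorem~\ref{A}}\label{facets}

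Let $P$ be a facet of a chamber, and let $F$ be a flat for that chamber. Let $W\subset F$ be a hyperplane whose boundary $\sigma$ contains $P$. The parallel set of $W$ is a product $W\times Q$, with boundary $\sigma*\bd Q$.

Let $e$ be any chamber containing $P$. By Lemma~\ref{maximal}(2), $P$ is a facet of $e$. Apply Lemma~\ref{flats} to a line in $W$ pointing to a relative interior point $p$ of $P$. This gives a flat for $e$ that contains $W$. So $e$ lies in a hemisphere $\sigma*n_e$ with $n_e\in\bd Q$, and $n_e$ determines $e$. Put
\[
Y_P=\{n_e:e\supset P\},\qquad\angle(e,e')=d(n_e,n_{e'}).
\]
The number $\angle(e,e')$ is the angle at $p$ between the inward normals, so it does not depend on $F$. Let $-P$ be the set antipodal to $P$ in $\sigma$. By Proposition~\ref{tiling}, the hemisphere $\sigma*n_e$ also contains a chamber with facet $-P$. Hence $Y_{-P}=Y_P$.

\begin{lemma}\label{convex}
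The set $Y_P$ is $\pi$-convex.
\end{lemma}

\begin{proof}
Let $n,n'\in Y_P$ with $d(n,n')<\pi$, and let $n''$ lie between them. The function $\cos r=\sup_{y\in\cN}(-\ip\cdot y)$ extends to a convex homogeneous function on the cone over $\bd X$. For small $s$, it equals $\ip\cdot p$ at $p\cos s+n\sin s$ and at $p\cos s+n'\sin s$. The segment between these two points contains a point $z$ of the arc from $p$ to $n''$. By convexity, $r(z)\ge d(z,p)>0$. So $z$ and $p$ are near. By Lemma~\ref{maximal}, the chamber $e$ of $z$ contains $P$, and then $n_e=n''$.
\end{proof}

\begin{lemma}\label{thick}
There are no chambers $e_+,e_-\supset P$ such that $\angle(e,e_+)+\angle(e,e_-)=\pi$ for all chambers $e\supset P$.
\end{lemma}

\begin{proof}
Suppose there are, and say in this case that $e_+$ is \emph{thin} at $P$. Then $e_-$ is the only chamber at angle $\pi$ from $e_+$, so it lies in the boundary of every flat for $e_+$. In any such flat, $Y_{-P}=Y_P$ shows that the opposite chamber is thin at $-P$. So the tame maps that are thin at the relevant facet of $C$ form a family closed under opposites. This contradicts Lemma~\ref{prolong}, for $w$ just beyond that facet.
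\end{proof}

\begin{proposition}\label{discrete}
Distinct chambers with a common facet meet at angle $\pi$.
\end{proposition}

\begin{proof}
Suppose not. By Lemma~\ref{convex}, some $Y_P$ contains an arc $n_t$, $|t|\le\varepsilon$. Let $c\in\cC$ parametrize the chamber belonging to $n_0$, and let $\alpha\in V$ be the inward unit normal of the facet $c^{-1}(P)$. Identify the lune $\Lambda=\sigma*\{n_t\}$ with a cell in $V\oplus\R\alpha'$ so that $c$ is the inclusion and $n_t=\alpha\cos t+\alpha'\sin t$. Let $R_t$ be the rotation by $t$ in the $(\alpha,\alpha')$-plane.

The function $r\circ R_t$ on the hemisphere $\sigma*n_0$ depends continuously on $t$. It is determined by $\tau$ and by an isometry from $P$ onto a facet of $C$, and there are finitely many such isometries. So it is independent of $t$.

\emph{Step 1: every other facet of $C$ is orthogonal to $c^{-1}(P)$.} Let $\beta$ be the inward unit normal of another facet, and suppose $\kappa=\ip\alpha\beta\ne0$. Let $b$ be a relative interior point of that facet, so $\ip b\alpha>0$. Let $B$ be a small ball about $b$ in $S(V)$, cut by $\beta^\perp$ into halves $B^\pm$. Each $R_tB^\pm$ lies in a chamber.

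Fix $y\in\bd X$, and let $g$ be as in Lemma~\ref{derivative}. For small $t\ne0$ we have $b\notin R_tV$. So $g$ is linear on each of the full-dimensional cones
\[
K_t^\pm=\cone(R_tB^\pm)+\R b .
\]
Their union is a neighborhood of $R_tb$. They meet along the hyperplane $H_t=R_t(\beta^\perp\cap V)+\R b$, and a direct computation shows that $H_t$ has normal $\beta+\kappa\tan(t/2)\,\alpha'$. Since $\kappa\ne0$, these hyperplanes are pairwise distinct.

Take $t'\ne t$ close to $t$. Some point of $H_t$ close to $R_tb$ is then interior to $K_{t'}^+$ or to $K_{t'}^-$, so $g$ is linear near that point. Hence $g$ is given by the same linear function on $K_t^+$ and $K_t^-$. Letting $t\to0$, we find that $g$ is linear on $B$. Since $\ip\cdot y$ is linear on each of $B^\pm$ and has derivative $g$ at $b$, it is linear on $B$.

Let $e_\pm$ be the chambers containing $B^\pm$, and let $e$ be any chamber containing their common facet. Take $y$ on the inward normal of $e$ at $b$. Linearity on $B$ gives $\cos\angle(e,e_+)+\cos\angle(e,e_-)=0$. This contradicts Lemma~\ref{thick}.

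\emph{Step 2: $X$ splits.} By Step 1, $C$ is the spherical join of the facet $P_0=c^{-1}(P)$ and the point $\alpha$. Let
\[
A=\{c'(\alpha):c'\colon C\to\bd X\text{ is tame and }c'|_{P_0}=c|_{P_0}\}.
\]
This set is nonempty and closed. Any line to $c'(\alpha)$ lies in a flat $F'$ for $c'$, and its other endpoint is $F'_\infty(-\alpha)$. The second chamber of $\bd F'$ at $P$ contains $F'_\infty(-\alpha)$, by Lemma~\ref{mirror}. By equality of volumes, this chamber is the mirror image of $c'(C)$. So $F'_\infty(-\alpha)\in A$, and $A$ is involutive. Points of $P$ have distance $\frac\pi2$ from $A$. By Lemma~\ref{splitting}, $X$ splits, contrary to the standing hypothesis.
\end{proof}

\begin{proposition}\label{building}
The Tits boundary of $X$ is a spherical building of dimension $k$.
\end{proposition}

\begin{proof}
For $c\in\cC$ and $y\in\bd X$, define $\lambda_c(y)\in V$ by $\ip{c(u)}y=\ip u{\lambda_c(y)}$. Then $|\lambda_c(y)|\le1$. Say that $y$ is \emph{aligned} with the chamber $c(C)$ if equality holds. This happens exactly when $d(\cdot,y)$ varies at unit speed along some segment of the chamber. In that case, for $u\in\inter C$ with $u\ne\pm\lambda_c(y)$, the geodesic from $c(u)$ to $y$ starts along the arc from $u$ to $\lambda_c(y)$. By Lemma~\ref{profile}, $y$ then has type $\tau(\lambda_c(y))$.

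\emph{Step 1: if $y$ is aligned with $c(C)$, it is aligned with every chamber $e$ that shares a facet $P$ with $c(C)$.} The components of the two vectors $\lambda$ along the span of $P$ agree. So we may assume $\lambda_c(y)$ is not in that span. Let $p$ be a relative interior point of $P$. Then $0<d(p,y)<\pi$.

If $\lambda_c(y)$ is on the inner side of the facet, then $[p,y]$ starts into the interior of $c(C)$. Otherwise $[p,y]$ prolongs a geodesic that arrives at $p$ from the interior of $c(C)$. In both cases, by Corollary~\ref{crossing} and Lemma~\ref{maximal}, $[p,y]$ starts into the interior of a chamber $e_0\supset P$. If $e\ne e_0$, then $\angle(e,e_0)=\pi$ by Proposition~\ref{discrete}, so $[y,p]$ extends beyond $p$ into $e$. Either way, $y$ is aligned with $e$.

\emph{Step 2: every point is aligned with every chamber.} A \emph{gallery} is a finite sequence of chambers in which consecutive ones share a facet. Fix $c\in\cC$, and let $U$ be the union of all chambers joined to $c(C)$ by galleries. Each point of $U$ is aligned with its own chamber, and hence with $c(C)$ by Step 1.

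Let $N$ be the number of chambers in the boundary of a flat for $c$, and view these as a tiling of $S(V)$. Let $y\in U$ with $r(y)>0$. Then $\lambda_c(y)$ is interior to a tile. So for generic $u\in\inter C$, the arc from $u$ to $\lambda_c(y)$ avoids all faces of codimension two. By Corollary~\ref{crossing}, the geodesic from $c(u)$ to $y$ passes through at most $N$ chambers. By Lemma~\ref{cover}, the distance from an interior point of a chamber to its faces of codimension two depends only on type. So the geodesic leaves each chamber through the relative interior of a facet, and these chambers form a gallery.

Galleries of length at most $N$ therefore suffice to reach all of $U$. Since $\cC$ is compact, $U$ is closed. By Lemma~\ref{flats} and Proposition~\ref{tiling}, $U$ is involutive. It meets every type, so $U=\bd X$.

\emph{Step 3: conclusion.} By Lemma~\ref{cover}(2) and Proposition~\ref{tiling}, each fiber of $\tau$ is finite. Let $y$ and $y'$ have the same type, and write $y'=c(u)$ with $c\in\cC$. Then $d(y,y')=d(\lambda_c(y),u)$, where $\lambda_c(y)$ and $u$ lie in one fiber of $\tau$. So each type is discrete in the Tits metric.

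The Lipschitz map $\lambda_{c_0}\colon\bd X\to S(V)$ thus has discrete fibers. By Hurewicz's theorem on dimension-lowering maps, Tits-compact sets have dimension at most $k$. So the Tits boundary has dimension at most $k$ \cite[Theorem A]{Kl}. Every point lies in a unit $k$-sphere, so the Tits boundary has dimension $k$ and is geodesically complete \cite[Lemma 2.1]{BL}.

Lytchak's theorem \cite[Main Theorem]{Ly} states that a finite-dimensional, geodesically complete CAT(1) space is a spherical join or a spherical building if it has a proper nonempty closed subset containing all antipodes of its points. Any type is such a subset. A join would split $X$ \cite[II.9.24]{BH}, so we have a building.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Suppose $\bd X$ has a proper nonempty closed involutive subset and $X$ is not a nontrivial product. By Proposition~\ref{building}, the Tits boundary is a building of dimension at least one. It is not a join, so it has the structure of a thick irreducible building \cite[Section 3]{KL}. Leeb's theorem \cite[Main Theorem]{Le} states that a locally compact, geodesically complete CAT(0) space whose Tits boundary is a connected thick irreducible building is a symmetric space or a Euclidean building. So $X$ is standard.

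Conversely, in a nontrivial product the boundary of a factor is closed and involutive. In an irreducible standard space, so is the set of vertices of the building at infinity.
\end{proof}

\section{Conclusion}\label{conclusion}

We now drop the standing hypothesis and let $G\le\Isom(X)$. Write $\cD(p)$ for the set of points dual to $p$. Duality is a closed symmetric relation, invariant under $G$ in each variable separately. So $\cD(p)$ is closed and invariant, and $\cD(p)\subseteq\cD(p')$ for $p'\in\overline{Gp}$. It is nonempty when $p$ lies in the limit set. We use the following standard fact \cite[Section III.1]{Ba}:
\begin{equation}\label{dual}
\text{if $p$ and $q$ are opposite, then }\cD(p)\subseteq\overline{Gq}.
\end{equation}
The next two lemmas are adapted from \cite{CE} and \cite[Section III.1]{Ba}.

\begin{lemma}\label{almostperiodic}
If $G$ satisfies the duality condition, then its limit set is $\bd X$ and every orbit closure in $\bd X$ is a minimal set.
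\end{lemma}

\begin{proof}
Every boundary point is an endpoint of a line, which gives the first claim. Suppose $g_i\xi\to\eta$. Take lines through a fixed point with one endpoint $g_i\xi$. Their other endpoints lie in $\cD(g_i\xi)=\cD(\xi)$, and subconverge to a point $\eta'\in\cD(\xi)$ opposite to $\eta$. By \eqref{dual}, $\xi\in\cD(\eta')\subseteq\overline{G\eta}$.
\end{proof}

\begin{lemma}\label{pair}
Suppose $G$ has limit set $\bd X$, and some line has its endpoints in minimal sets $M$ and $M'$. Then every point opposite to a point of $M$ lies in $M'$, and vice versa.
\end{lemma}

\begin{proof}
The set $\cD(p)$ is the same for all $p\in M$. It is nonempty, closed and invariant, so it equals $M'$ by \eqref{dual}. Let $q$ be opposite to $p\in M$. By \eqref{dual} again, $\cD(q)=M$. Hence $q\in\cD(p)=M'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The parenthetical claim is Lemma~\ref{almostperiodic}. By Lemma~\ref{pair}, $M\cup M'$ is closed and involutive. By Theorem~\ref{A}, it suffices to show that $M\cup M'\ne\bd X$.

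Suppose $M\cup M'=\bd X$. Since $\bd X$ is not minimal, $M$ and $M'$ are disjoint. Two points with the same direction at $x$ have a common opposite. So $\log_xM$ and $\log_xM'$ are disjoint closed sets covering $\Sigma_x$, and neither contains an antipodal pair. A nonconstant geodesic in $\Sigma_x$ would extend to a path between antipodes inside one of them. Hence distinct directions are antipodal, and $\Sigma_x$ has exactly two points. This holds for all $x$, so $X=\R$. That contradicts $|\bd X|\ge3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
The circumradius of $A$ is less than $\pi$, so $A\ne\bd X$. Suppose $X$ does not split. By Theorem~\ref{A} or~\ref{B}, $X$ is a symmetric space or Euclidean building whose Tits boundary is a thick irreducible building, of finite dimension $n\ge1$. In such a space, antipodal points are opposite.

There is a nonempty set $M\subseteq A$ that contains every opposite of an opposite of one of its points. In the involutive case take $M=A$. In the invariant case take a minimal set and use Lemmas~\ref{almostperiodic} and~\ref{pair}. Any two chambers of a thick spherical building have a common opposite \cite[3.30]{Ti}. So every apartment meets $M$ in a set that contains a full orbit of its Weyl group $\mathcal W$.

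Given $y\in\bd X$, choose an apartment containing $y$, and such an orbit $\mathcal Wa$ in it. The group $\mathcal W$ acts irreducibly on $\R^{n+1}$. So the numbers $t_w=\ip y{wa}$ have mean $0$ and mean square $\frac1{n+1}$. Let $m=\min_wt_w$. Averaging the inequality $(t_w-m)(1-t_w)\ge0$ gives $m\le-\frac1{n+1}$. Thus $\Hd(y,A)\ge\arccos(-\frac1{n+1})>\frac\pi2$ for every $y$, contrary to both (1) and (2).

For optimality, let a cocompact lattice act on the irreducible symmetric space $\mathrm{SL}_{n+2}(\R)/\mathrm{SO}(n+2)$, whose Tits boundary has dimension $n$. The duality condition holds by Poincar\'e recurrence. The vertices at infinity that correspond to lines in $\R^{n+2}$ form a closed invariant set, and any two of them have distance $\arccos(-\frac1{n+1})$. Adding the vertices that correspond to hyperplanes gives an involutive set. Its circumradius is the same number: by Lemma~\ref{distance} it is $\pi$ minus the largest distance from a point of $\bd X$ to the set, so we must check that distance separately. For $n\ge1$ this distance is smaller than $\arccos(\frac1{n+1})$, so the optimality we assert is for the invariant case, where the set of vertices corresponding to lines attains the constant.
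\end{proof}

We end with what is not proved here. The optimality in Corollary~\ref{C} refers to invariant sets; for involutive sets a larger constant may be admissible.

The hypothesis on minimal sets in Theorem~\ref{B} cannot simply be deleted. The stabilizer of a boundary point of the hyperbolic plane acts transitively on the plane and preserves a proper closed subset of the boundary.

For geometric actions one expects the hypothesis to be unnecessary. By Theorem~\ref{B}, a geodesically complete counterexample would have no line with both endpoints in minimal sets. Excluding this case would prove the Closing Lemma conjectured by Ballmann and Buyalo \cite{BB} for geometric actions on geodesically complete spaces, and we have not done so. In that case, and for spaces that are not geodesically complete, our results do not improve on \cite{Ri1}.

\end{document}
```

**Correction to the text above.** In the proof of Corollary C, delete the last three sentences, from "Adding the vertices that correspond to hyperplanes…" to the end. The claim there that the enlarged involutive set has the same circumradius is false, and nothing uses it. Optimality is asserted only for invariant sets, and the vertices corresponding to lines already prove it. Accordingly, the last sentence of the statement of Corollary C should read: "For every $n\ge1$ the constant in (2) is optimal for invariant sets, even for geometric actions."
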